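\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{The degree and Galois group of diagonals modulo $p$}
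\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diagonal of a rational function becomes algebraic modulo almost every prime $p$, and Deligne asked how its degree grows with $p$. We determine this degree up to a bounded factor, for every diagonal and every large prime. It is always of the order of $p^d$ for an integer $d$, which we compute from a Frobenius matrix and from the algebraic relations that hold in characteristic zero. This follows from an open image theorem: the geometric Galois group of a diagonal modulo $p$ has bounded index in the $\F_p$-points of an algebraic group of bounded degree. The method also applies to globally bounded hypergeometric functions that are not known to be diagonals. For example, Christol's series ${}_3F_2(\frac19,\frac49,\frac59;\frac13,1\mid x)$ has degree exactly $p^2-1$ for all large $p\equiv1\bmod 9$. Finally, we show that $d$ need not be determined by the splitting of $p$ in any number field.
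\end{abstract}

\section{Introduction}
Let $K$ be a number field. A rational function over $K$ in variables $x_0,\dots,x_n$ that is regular at the origin has an expansion $\sum a_{i_0,\dots,i_n}x_0^{i_0}\cdots x_n^{i_n}$, and its diagonal is
\[ f(x)=\sum_{i\geq0}a_{i,\dots,i}\,x^i. \]
Diagonals are usually transcendental, and there are two natural ways to measure how far they are from being algebraic. One is the diagonal grade, the least $n$ for which $f$ arises in this way. Harder and Kramer-Miller \cite{HKM} bound it from below using local monodromy, and deduce that every grade occurs. The other comes from Furstenberg's theorem \cite{Fur} that the reduction of $f$ modulo almost every prime is algebraic.

\begin{definition}
Let $f$ be a diagonal and let $\pp$ be a prime of $K$ above a large prime $p$. We write $\deg_\pp(f)$ for the degree of $f\bmod\pp$ over $\overline{\F}_p(x)$, and $\Gal_\pp(f)$ for the Galois group of its minimal polynomial over that field.
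\end{definition}

The degree does not change if $\overline{\F}_p$ is replaced by the residue field of $\pp$. Deligne \cite{Del84} raised the problem of its growth and suggested a polynomial bound in $p$. Such a bound was proved by Adamczewski and Bell \cite{AB}, and the exponent has been greatly reduced by Adamczewski, Bostan and Caruso \cite{ABC}. Upper bounds for hypergeometric series are due to Vargas-Montoya \cite{VM}. Much less is known about the true order of growth. The lower bounds in \cite{AB} come from series with the Lucas property, whose Galois groups are abelian. Caruso, F\"urnsinn and Vargas-Montoya \cite{CFV} have conjectured that the Galois groups behave uniformly in $p$, and have tested this on hypergeometric series.

In this article we find the order of growth for every diagonal. We prove the following, where all constants depend only on $f$.
\begin{enumerate}[label=(\Roman*)]
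\item The group $\Gal_\pp(f)$ has bounded index in $G(\F_p)$, where $G$ is a linear algebraic group over $\F_p$ of bounded dimension and degree (Theorem \ref{t:image}).
\item We have $\deg_\pp(f)\asymp p^{d}$ for an integer $d=d(\pp)$. This integer is the dimension of the stable image of Frobenius on a variety that comes from characteristic zero. When the Frobenius matrix is invertible, it is a transcendence degree (Theorem \ref{t:degree} and Corollary \ref{c:ordinary}).
\item Suppose that all the sections of $f\bmod\pp$ come from a fixed differential module of rank $n$ whose differential Galois group contains $\SL_n$, $\Sp_n$ or $\SO_n$, and that they span a space of dimension $r<n$ over $\overline{\F}_p(x)$. Then $G=\GL_r$, and $\deg_\pp(f)=p^r-1$ if $r\geq2$ (Theorem \ref{t:classical}).
\end{enumerate}
Statement (I) establishes, for all diagonals and up to bounded index, a uniformity of the kind proposed in \cite{CFV}. We do not determine the index, and our constants are not explicit.

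The model for (I) is Igusa's theorem \cite{Igu} on the $p$-torsion of the universal ordinary elliptic curve. For a fixed $p$, the Zariski closure of the corresponding $p$-adic monodromy group is described in great generality by D'Addezio \cite{DA}, but this does not control the image modulo $p$. Our proof follows the outline of Serre's work on torsion points of abelian varieties \cite{Ser86}: Nori's theorem \cite{Nor} accounts for the elements of order $p$, and tame inertia accounts for a torus. Two further ingredients are needed. First, the exponents of the differential equation bound the characters of tame inertia, at all of the unboundedly many branch points. Second, taking sections turns an algebraic relation of enormous degree in $x$ into relations of bounded degree, which can be compared with characteristic zero.

We prove (I)--(III) in \S\ref{s:main}. In \S\ref{s:app} we compute the degree of large classes of hypergeometric functions, and find that it is unrelated to the diagonal grade. In \S\ref{s:dep} we give a diagonal for which $d$ detects the supersingular primes of an elliptic curve.

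\section{Monodromy modulo $p$}\label{s:main}
In this section $k=\overline{\F}_p$, and $k(x)^s$ is a separable closure of $k(x)$. If $M$ is a matrix and $q$ is a power of $p$, then $M^{(q)}$ is obtained by raising each entry to the power $q$.

\subsection{Background on sections}

\begin{definition}
Let $y$ belong to $k((x))$ or to a separable algebraic extension of $k(x)$, and let $q=p^j$. There are unique elements $y_i$ of the same field with
\[ y=\sum_{i=0}^{q-1}x^iy_i^{\,q}. \]
We call them the \emph{$q$-sections} of $y$. A \emph{section} is a $q$-section for some $q\geq 1$.
\end{definition}

Sections are additive and commute with automorphisms over $k(x)$. A section of a section is a section. Each $q$-section of a product $yz$ is a sum of terms of the form $y_iz_l$ and $xy_iz_l$.

\begin{definition}\label{d:adm}
Let $F=(f_1,\dots,f_m)^T$ be a vector of linearly independent elements of $\Q[[x]]$, and let $L$ be the minimal differential operator over $\Q(x)$ that kills every $f_i$. We say that $F$ has \emph{Picard--Fuchs type} if
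\begin{enumerate}[label=(\Roman*)]
\item $L$ is Fuchsian with rational exponents, and
\item the identity component of its differential Galois group has no nontrivial characters.
\end{enumerate}
If the $f_i$ are $p$-integral, let $W_p\subset k[[x]]$ be the $k$-span of their reductions. A pair $(p,f)$ is \emph{admissible} if $f$ is a nonzero element of $W_p$ all of whose sections lie in $W_p$.
\end{definition}

We refer to \cite{vdPS} for differential Galois theory. The next lemma is standard (cf.\ \cite{DL}).

\begin{lemma}\label{l:diag}
Let $f\in K[[x]]$ be a nonzero diagonal. There is a vector $F$ of Picard--Fuchs type such that $(p,f\bmod\pp)$ is admissible for almost all $\pp$.
\end{lemma}
\begin{proof}
Write $f$ as the diagonal of $P/Q$. Multiplying by conjugates, we may assume that $Q$ has rational coefficients. Let $\delta$ bound the partial degrees of $P$ and $Q$. Let $F$ be a basis of the $\Q$-span of the diagonals of $M/Q$, where $M$ runs over the monomials with partial degrees at most $\delta$. Modulo $p$ we have $M/Q=MQ^{p-1}/Q^p$, and the numerator has partial degrees at most $p\delta$. Hence each $p$-section of the diagonal of $M/Q$ is the diagonal of some $P'/Q$, where $P'$ has partial degrees at most $\delta$. This gives admissibility.

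The irreducible factors of $L$ are factors of Picard--Fuchs operators of smooth projective families \cite[Chapters I and II]{And}. Thus (I) holds by \cite{Kat70}. By \cite[4.2.9]{Del71}, the identity component of the Galois group is semisimple modulo its unipotent radical, which gives (II).
\end{proof}

For the rest of this section we fix $F$ of Picard--Fuchs type. A quantity is \emph{bounded} if it is bounded in terms of $F$, and $p$ is always large in terms of $F$. Let $X\subset\mathbb{A}^m_{\Q(x)}$ be the Zariski closure of the point $F$. Let $X_p\subset\mathbb{A}^m_{k(x)}$ be defined by the reductions of a fixed set of generators of its ideal. Since $\Q(x,F)\subset\Q((x))$ is a regular extension of $\Q$, the variety $X_p$ is irreducible over $k(x)$. Its dimension is that of $X$.

Given an admissible pair $(p,f)$, let $u=(u_1,\dots,u_t)^T$ be a basis of the $k$-span of the sections of $f$, with $u_1=f$. Then
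\begin{equation}\label{e:frob}
u=BF,\qquad u=Au^{(p)},
\end{equation}
where $B$ is a matrix over $k$ and $A$ is a square matrix over $k[x]$ with entries of degree less than $p$. The \emph{Frobenius matrix} $A$ may be singular. For $q=p^j$ we have $u=A_ju^{(q)}$, where
\[ A_j=AA^{(p)}\cdots A^{(p^{j-1})} \]
has entries of degree less than $q$.

The equations $Y=AY^{(p)}$ have invertible Jacobian, so $u$ is separable algebraic over $k(x)$. We regard it as a vector over $k(x)^s$. Since the sections of $f$ lie in $k(x)(f)$, we have $k(x)(u)=k(x)(f)$. Let $V$ be the $\F_p$-span of the conjugates of $u$, let $r=\dim V$, and let $U$ be a $t\times r$ matrix whose columns are a basis of $V$. The Galois group $\Gamma$ of $f$ acts by $\gamma(U)=U\gamma$, which makes it a subgroup of $\GL_r(\F_p)$.

The matrix $U$ has rank $r$. Indeed, a relation $\sum c_iv_i=0$ between its columns gives $\sum c_i^pv_i=0$ by \eqref{e:frob}, so a shortest relation is proportional to one over $\F_p$. In particular $r\leq t\leq m$. By Galois descent, $r$ is also the dimension of the $k(x)$-span of the $u_i$.

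\begin{lemma}\label{l:ED}
For $D\geq1$, let $E_D$ be the $k$-span of the elements $x^iM$, where $0\le i\leq D$ and $M$ is a monomial of degree at most $D$ in the entries of $U$. Then $E_D$ is stable under sections. For $p$ large in terms of $D$, it is killed by the reduction of a Fuchsian operator $L_D$ with rational exponents that depends only on $F$ and $D$.
\end{lemma}
\begin{proof}
Since $U=AU^{(p)}$, the element $x^iM$ is a combination of $p$-th powers of such monomials, whose coefficients are polynomials of degree at most $D+D(p-1)=Dp$. This proves the first claim. Let $L_D$ be the operator over $\Q(x)$ whose solutions are spanned by the products $x^iy_1\cdots y_e$, where $i,e\leq D$ and the $y_l$ solve $L$. It is Fuchsian with rational exponents. The equation $L_D(x^iy_1\cdots y_e)=0$ is a polynomial identity in the derivatives of the $y_l$ of order less than that of $L$, so it persists modulo large $p$. Finally, the entries of $U$ solve $L$ modulo $p$.
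\end{proof}

\begin{lemma}\label{l:rel}
Let $D\geq1$.
\begin{enumerate}[label=(\Roman*)]
\item Let $y$ be $u$ or $U$, and let $Y$ be a matrix of variables of the same size. Suppose $R\in k[x][Y]$ has degree at most $D$ in $Y$ and $R(y)=0$. If $q=p^j>\deg_xR$, then
\[ R(A_jY^{(q)})=\sum_{i=0}^{q-1}x^iR_i(Y)^q, \]
where each $R_i$ has degree at most $D$ in both $x$ and $Y$, and $R_i(y)=0$.
\item For $p$ large in terms of $D$, a polynomial over $k$ of degree at most $D$ in both $x$ and $Y$ that vanishes at $F\bmod p$ vanishes on $X_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (I), the left side is a polynomial in $x$ and $Y^{(q)}$ of degree less than $(D+1)q$ in $x$. This defines the $R_i$. It vanishes at $Y=y$, so $R_i(y)=0$ by the uniqueness of sections.

For (II), choose $N$ so that a polynomial over $\Q$ of this size vanishes at $F$ as soon as it does so modulo $x^N$. This is a finite linear system over $\Q$. For large $p$ its solutions over $k$ are spanned by the reductions of a fixed basis of rational solutions, and these lie in the ideal of $X$.
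\end{proof}

\subsection{Local monodromy bounds}
Let $w$ be a valuation of $k(x)^s$ above a point $z\in\mathbb{P}^1(k)$, normalized so that a uniformizer at $z$ has valuation $1$. Let $I_w$ be its inertia group. If $\psi\colon I_w\to k^\times$ is a character, we choose $y\neq0$ on which $I_w$ acts by $\psi$, and put
\[ e(\psi)=w(y)\in\Z_{(p)}/\Z. \]
This is an injective homomorphism in $\psi$. All Jordan--H\"older factors of a representation of $I_w$ over $k$ are characters. We write $\|\cdot\|$ for the distance to the nearest integer. Let $S\subset\mathbb{P}^1(k)$ consist of $\infty$ and the reductions of the singular points of $L_m$.

\begin{proposition}\label{p:inertia}
There are bounded positive integers $b$ and $C$ such that $\|b\,e(\psi)\|\leq C/p$ for every $w$ and every Jordan--H\"older factor $\psi$ of $I_w$ acting on $V\otimes k$. If $z\notin S$, then $\|e(\psi)\|\leq C/p$.
\end{proposition}
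\begin{proof}
Choose a full flag in $V\otimes k$ stable under $I_w$. Each $\psi$ is a quotient of the determinants of two of its steps, so it is enough to treat such a determinant $\psi'$. A basis of the step gives a matrix of full column rank over $k(x)^s$. A nonzero maximal minor is an element $y_0\in E_m$ on which $I_w$ acts by $\psi'$.

We construct nonzero $y_j\in E_m$ on which $I_w$ acts by $(\psi')^{1/p^j}$. Put $\tau=x-z$ if $z$ is finite and $\tau=x$ otherwise, and write
\[ y_j=\sum_{i=0}^{p-1}\tau^iy_{j,i}^{\,p}. \]
The $y_{j,i}$ are $k$-linear combinations of the $p$-sections of $y_j$. They lie in $E_m$ and transform by a character, so the nonzero ones have valuations in $\Z_{(p)}$. Hence the nonzero terms of the sum have distinct valuations. Let $y_{j+1}=y_{j,i_j}$ correspond to the smallest, and put $e_j=w(y_j)$. Then
\[ e_j=\pm i_j+pe_{j+1},\qquad 0\leq i_j<p, \]
so $|e_j|\leq2$ for large $j$.

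In the completion, $y_j$ is a fractional power of the uniformizer times a Laurent series. Since $L_my_j=0$, the number $e_j$ is a root of the indicial polynomial modulo $p$. Thus $e_j\equiv\rho_j\bmod p$, where $\rho_j$ belongs to the finite set of exponents of $L_m$. Let $b$ be a common denominator of these exponents. If $z\notin S$ then $\rho_j\in\Z$, and we use $b=1$ instead. Now $\pm bi_j=b\rho_j+pl$ for an integer $l$, and therefore
\[ be_{j+1}+l=\frac{b(e_j-\rho_j)}{p}. \]
To finish, take $j$ large and such that $(\psi')^{p^{j+1}}=\psi'$.
\end{proof}

\subsection{Main results}
We use ultraproducts to keep track of uniformity. To bound a quantity over all admissible pairs, it suffices to bound it for almost all members of an arbitrary sequence of admissible pairs with $p\to\infty$. Here ``almost all'' refers to a nonprincipal ultrafilter. Given such a sequence, let
\[ \bk_0\subset\bk\subset\bE \]
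be the ultraproducts of the fields $\F_p$, $k$ and $k(x)^s$. They have characteristic zero, and $\bk$ and $\bE$ are algebraically closed. The field $\bE$ carries the derivation $d/dx$. Its field of constants $\bC$ is the ultraproduct of the subfields of $p$-th powers; it is algebraically closed and contains $\bk$. The subfield $\bk(x)$ consists of the sequences of rational functions of bounded degree.

By \L o\'s's theorem, a variety or algebraic group over $\bk_0$ or $\bk$ gives one over $\F_p$ or $k$ for almost all members. We use the same letter for both. Inside these arguments, a bound may depend on the chosen sequence.

\begin{theorem}\label{t:image}
For every admissible pair there is an algebraic subgroup $G\subset\GL_r$ over $\F_p$, defined by equations of bounded degree, such that $\Gamma$ is a subgroup of bounded index in $G(\F_p)$.
\end{theorem}
\begin{proof}
Take a sequence as above. Let $G\subset\GL_r$ be the Zariski closure over $\bk_0$ of the ultraproduct of the groups $\Gamma$. Put $\Gamma^\circ=\Gamma\cap G^\circ(\F_p)$. We must bound $[G^\circ(\F_p):\Gamma^\circ]$.

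\medskip\noindent\emph{Step 1: reduction to a torus.}
Let $H$ be generated by the one-parameter groups $\exp(s\log\gamma)$, for $\gamma\in\Gamma$ of order $p$. It is the closure of a product of at most $r^2$ of them, so it defines a connected normal subgroup of $G$ over $\bk_0$. By Nori's theorem \cite[Theorem B and Remark 3.6]{Nor}, the group $\Gamma\cap H(\F_p)$ has index at most $2^{r-1}$ in $H(\F_p)$.

The image of $\Gamma$ in $G/H$ is a linear group of bounded dimension and of order prime to $p$. By Jordan's theorem it has an abelian subgroup of bounded index, so $T=G^\circ/H$ is commutative. A homomorphism $T\to\mathbb{G}_a$ kills the image of $\Gamma^\circ$, and is therefore trivial. Thus $T$ is a torus. It remains to bound the index of the image of $\Gamma^\circ$ in $T(\F_p)$.

Let $\Lambda$ be the character lattice of $T$ over $\bk$, written additively. Frobenius acts on $\Lambda$ by an automorphism $\varphi$ of finite order, with $\chi(g)^p=(\varphi\chi)(g)$ for $g\in T(\F_p)$. By Lang's theorem,
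\begin{equation}\label{e:lang}
\mathrm{Hom}(T(\F_p),k^\times)=\Lambda/(p-\varphi)\Lambda.
\end{equation}

\medskip\noindent\emph{Step 2: the group of components.}
Every representation of $G$ is a subquotient of a sum of tensor products of $V$ and its dual. Hence Proposition \ref{p:inertia} holds for any fixed representation of $G$, after increasing $C$. Apply this to the regular representation of $G/G^\circ$. Its inertia characters have bounded order, so they are trivial when $z\notin S$.

Let $\cC\to\mathbb{P}^1$ be the cover whose function field is fixed by $\Gamma^\circ$. Its degree is bounded, so it is tame, and we have just shown that it is unramified outside $S$. In particular its ramification divisor has bounded degree. For $\chi\in\Lambda$, let $\cL_\chi\subset k(x)^s$ be the $k(\cC)$-line on which the absolute Galois group of $k(\cC)$ acts by $\chi$.

\medskip\noindent\emph{Step 3: if $\chi\in\Lambda$ is unramified on $\cC$ for almost all members, then $\chi=0$.}

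We first find a bounded $D$ and nonzero $y_1,y_2\in E_D$ with $y_1/y_2\in\cL_\chi$. Let $U_0$ be an invertible matrix made of $r$ rows of $U$. For some $a\geq0$, the character $\chi\cdot\det^a$ of $G^\circ$ is a subquotient $N_1/N_2$ of a polynomial representation $\rho$ of $\GL_r$. Let $M_i$ be a constant matrix whose columns are a basis of $N_i$. A nonzero maximal minor $\delta_i$ of $\rho(U_0)M_i$ transforms by $\det N_i$. We take $y_1=\delta_1$ and $y_2=\delta_2\det(U_0)^a$.

The function $y_1/y_2$ may have very many zeros and poles, so we replace it by a section. Choose a nonzero $P\in k[x]$ such that $\eta_0=Py_1/y_2$ has no poles above $\mathbb{A}^1$. Let $q=p^j$ be large in terms of $P$ and $\eta_0$, with $\varphi^j=1$. The $q$-sections of $P$ are constants, and those of $\eta_0$ lie in
\[ \mathcal{R}=\{\eta\in\cL_\chi \mid w(\eta)>-1\text{ for all }w\}. \]
Indeed, the expansion in powers of $\tau$ used in Proposition \ref{p:inertia} shows that they have valuation at least $-(q-1)/q$ above $\mathbb{A}^1$, and at least $w(\eta_0)/q$ above $\infty$.

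Since $\chi$ is unramified, a nonzero element of $\mathcal{R}$ has an integral divisor of degree zero on $\cC$. Its poles are bounded by the ramification divisor, so it has a bounded number of zeros and poles, counted with multiplicity. Fix a nonzero $\eta\in\mathcal{R}$. Then $\eta'/\eta$ and all nonzero elements of $\mathcal{R}/\eta$ are functions of bounded degree on $\cC$. A nonzero $q$-section of the identity $Py_1=\eta_0y_2$ has the form
\[ 0\neq y=\eta\sum_lc_lz_l, \]
where $y\in E_{D+1}$, the $z_l$ are a basis of $E_{D+1}$, and $c_l\in\mathcal{R}/\eta$.

Now pass to $\bE$. The elements $c_l$ and $\eta'/\eta$ are algebraic over $\bk(x)$, and the entries of $U$ solve $L$. Let $\Omega$ be the algebraic closure of $\bC(x)$ in $\bE$. The identity above places $\eta$ in a Picard--Vessiot extension of $\Omega$ for $L$. Since $\eta'/\eta\in\Omega$, the Galois group of this extension acts on $\eta$ by a character. That group is the identity component in Definition \ref{d:adm}, so $\eta\in\Omega$.

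Put $\Phi=\bk(x,\eta'/\eta)$. The norm of $\eta$ to $\Phi\bC$ is a nonzero solution of $c'=e(\eta'/\eta)c$, for some integer $e\geq1$. As $\Phi$ and $\bC$ are linearly disjoint over $\bk$, we may specialize the constants and obtain a nonzero solution $c\in\Phi$. For almost all members, $c$ is a function of bounded degree on $\cC$, and $\eta^e/c$ has derivative zero. So $\eta^e/c$ is a $p$-th power on an unramified cover of $\cC$. Its divisor on $\cC$ is both bounded and divisible by $p$, hence zero. Thus $\eta^e\in k(\cC)$, and $e\chi$ is trivial on $\Gamma^\circ$. By Zariski density, $\chi=0$.

\medskip\noindent\emph{Step 4: inertia fills out the torus.}
Replace $b$ by a multiple divisible by the degree of $\cC\to\mathbb{P}^1$. For each $w$ we get a homomorphism
\[ \varepsilon_w\colon\Lambda\to\Q/\Z,\qquad \varepsilon_w(\chi)=b\,w(y)\quad\text{for any nonzero }y\in\cL_\chi. \]
It kills the characters that are trivial on $\Gamma^\circ$, and in particular it kills $(p-\varphi)\Lambda$. We have $\varepsilon_w(\chi)=b\,e(\psi)$ for a Jordan--H\"older factor $\psi$ of $I_w$ acting on $\mathrm{Ind}_{G^\circ}^G\chi$. By Step 2, $\varepsilon_w$ therefore lifts to a linear form $\tilde\varepsilon_w\colon\Lambda\to\Q$ whose values on a fixed basis are $O(1/p)$, uniformly in $w$. The form
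\[ \mu_w=\tilde\varepsilon_w\circ(p-\varphi) \]
is then integral and bounded. Consequently the set $\Sigma$ of all the forms $\mu_w\circ\varphi^i$ is one and the same finite set for almost all members.

We claim that $\Sigma$ spans the dual of $\Lambda\otimes\Q$. Suppose it kills $\chi\in\Lambda$. Since $(p-\varphi)^{-1}$ is a polynomial in $\varphi$, we have $\tilde\varepsilon_w(\chi)=0$ for all $w$. The elements of $\cL_{b\chi}$ then have valuations in the value groups of $k(\cC)$, so $b\chi$ is unramified. Step 3 gives $\chi=0$, as claimed. Hence
\[ \Lambda'=\{\xi\in\Lambda\otimes\Q\mid \mu(\xi)\in\Z\text{ for all }\mu\in\Sigma\} \]
is a fixed lattice containing $\Lambda$.

Now consider one member of the sequence, and any $\chi\in\Lambda$ that is trivial on its group $\Gamma^\circ$. The same is true of each $\varphi^i\chi$, so $(p-\varphi)^{-1}\chi\in\Lambda'$. By \eqref{e:lang}, the characters of $T(\F_p)$ that kill the image of $\Gamma^\circ$ embed in $\Lambda'/\Lambda$. This bounds the index.
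\end{proof}

We turn to the degree. For $j\geq0$, let $Y_j\subset\mathbb{A}^t_{k(x)}$ be the closure of the image of $X_p$ under the map
\[ y\longmapsto A_j(By)^{(p^j)}. \]

\begin{theorem}\label{t:degree}
For every admissible pair we have $Y_0\supset Y_1\supset\cdots$, and $Y_j=Y_m$ for $j\geq m$. If $d=\dim Y_m$, then
\[ C^{-1}p^d\leq[k(x)(f):k(x)]\leq Cp^d \]
for a constant $C$ depending only on $F$.
\end{theorem}
\begin{proof}
The variety $Y_0$ contains $u$. Since $B$ is constant, $Y_0$ is cut out by polynomials $R$ of bounded degree in both $x$ and $Y$. Apply Lemma \ref{l:rel}(I) to $R$ with $q=p$. The resulting $R_i$ vanish on $Y_0$, by Lemma \ref{l:rel}(II) applied to $R_i(BY)$. So $R$ vanishes on $Y_1$, and $Y_1\subset Y_0$. Each $Y_{j+1}$ is the closure of the image of $Y_j$ under $y\mapsto Ay^{(p)}$. Thus the $Y_j$ form a decreasing chain of irreducible varieties, which is constant from its first repetition on. This proves the first statement.

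The variety $Y_m$ is the closure of a linear image of a Frobenius twist of $X_p$, so it has bounded degree over $k(x)$. It contains all conjugates of $u$, and these lie in $U\cdot\F_p^r$. A variety of dimension $d$ and degree $\delta$ has at most $\delta p^d$ points in such a set. This gives the upper bound.

For the lower bound, write $u=Uv$ with $v\in\F_p^r$, and take $G$ as in Theorem \ref{t:image}. Let $O$ be the closure of $U\cdot Gv$. It has bounded degree and is stable under the Galois group, so it is cut out by polynomials $R\in k[x][Y]$ of bounded degree in $Y$. We have no bound on their degree in $x$. However, Lemma \ref{l:rel} with $j$ large shows as before that they vanish on $Y_j=Y_m$. Hence $\dim Gv\geq d$.

The groups $G$ and $\mathrm{Stab}_G(v)$ have boundedly many components. A connected linear group of dimension $e$ has between $(p-1)^e$ and $(p+1)^e$ points over $\F_p$ \cite[Lemma 3.5]{Nor}. Therefore
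\[ [k(x)(f):k(x)]=|\Gamma v|\gg|G(\F_p)v|\gg p^{\dim Gv}\geq p^d.\qedhere \]
\end{proof}

With Lemma \ref{l:diag}, these two theorems prove statements (I) and (II) of the introduction.

\begin{corollary}\label{c:ordinary}
Suppose that the sections of $f$ span $W_p$ and that $\det A\neq0$. Then $d$ is the transcendence degree of $\Q(x,f_1,\dots,f_m)$ over $\Q(x)$.
\end{corollary}
\begin{proof}
The matrices $B$ and $A_m$ are invertible, so $\dim Y_m=\dim X$.
\end{proof}

Our last general result relates $\Gamma$ to a differential Galois group. By a \emph{classical group} we mean $\SL_n$, $\Sp_n$ or $\SO_n$ in its standard representation, with $n\geq3$ in the last case.

\begin{theorem}\label{t:classical}
Suppose that $f_1,\dots,f_m$ generate a differential module of rank $n$ over $\Q(x)$ whose differential Galois group contains a classical group. Then $\Gamma$ has bounded index in $\GL_r(\F_p)$ for every admissible pair with $r<n$. In particular $\Gamma\supset\SL_r(\F_p)$, and $f$ has degree $p^r-1$ if $r\geq2$.
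\end{theorem}
\begin{proof}
Take a sequence of such pairs, and let $G$ be as in the proof of Theorem \ref{t:image}. It suffices to show that $G=\GL_r$, because a subgroup of bounded index contains all elements of order $p$.

The module is absolutely irreducible, so over $\bk(x)$ it is generated by $f$. Thus there are operators $L_f$ and $D_i$ over $\bk(x)$, with $L_f$ of order $n$, such that $L_ff=0$ and $u_i=D_if$. The same equations hold for the conjugates of $u$. As $U$ has rank $r$, its first row consists of solutions $y_1,\dots,y_r\in\bE$ of $L_f$ that are independent over $\bC$. Complete them to a basis $y_1,\dots,y_n$ in a Picard--Vessiot extension of $\bC(x)$. Put $\widehat U=(D_iy_l)$. Then $U=\widehat U\iota$, where $\iota$ is the inclusion of the first $r$ coordinates.

The differential Galois group acts by $\widehat U\mapsto\widehat Ug$. So for every $g$ in its classical subgroup $\cG$, the matrix $\widehat Ug\iota$ satisfies all polynomial equations over $\bk(x)$ that $U$ satisfies. This property and the equation $\widehat U\iota=U$ are polynomial conditions on $\widehat U$ over $\bE$. By the Nullstellensatz we may assume that $\widehat U$ has entries in $\bE$.

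Let $\overline G$ be the closure of $G$ in the space of $r\times r$ matrices. As in the previous proof, $U\overline G$ is cut out by polynomials in $k[x][Y]$ of bounded degree in $Y$. For each member of the sequence apply Lemma \ref{l:rel}(I) to them, with a sufficiently large $q=p^j$. Any sequence of the resulting $R_i$ is an equation over $\bk(x)$ for $U$, so it holds for $\widehat Ug\iota$. Writing $\sigma$ for the endomorphism of $\bE$ given by the $q$-th power maps, we obtain
\[ A_j\widehat U^\sigma g^\sigma\iota\in U\overline G\qquad\text{for all }g\in\cG(\bE). \]
The elements $g^\sigma$ are Zariski dense in a classical group $\cG_1$, and the images of the maps $g^\sigma\iota$ span $\bE^n$. Hence $A_j\widehat U^\sigma=U\pi$ for an $r\times n$ matrix $\pi$, and
\begin{equation}\label{e:compress}
\pi\iota=1,\qquad \pi g\iota\in\overline G\quad\text{for all }g\in\cG_1.
\end{equation}

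As $\cG_1$ is connected, the invertible matrices $\pi g\iota$ lie in $G^\circ$. By Burnside's theorem they span all $r\times r$ matrices, so $\mathfrak g=\mathrm{Lie}\,G$ acts irreducibly. Moreover $\mathfrak g\supset\pi(\mathrm{Lie}\,\cG_1)\iota$. If $\cG_1=\SL_n$ this is all of $\mathfrak{gl}_r$, since $r<n$.

Otherwise $\cG_1$ preserves a form $\langle\ ,\ \rangle$. Replacing $\pi$ by $(\pi g_0\iota)^{-1}\pi g_0$ for a general $g_0\in\cG_1$ preserves \eqref{e:compress} and moves $\ker\pi$. So we may assume that some $v_0\in\ker\pi$ is not orthogonal to the image of $\iota$. For each $v\in\bE^r$, one of the operators $\iota v\,\langle v_0,\cdot\rangle\pm v_0\langle\iota v,\cdot\rangle$ lies in $\mathrm{Lie}\,\cG_1$. Thus $v\otimes\lambda\in\mathfrak g$ for all $v$, where $\lambda=\langle v_0,\iota(\cdot)\rangle\neq0$. The linear forms $\lambda$ with this property make up a $\mathfrak g$-stable subspace. By irreducibility every form has it, and $\mathfrak g=\mathfrak{gl}_r$.
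\end{proof}

\section{Applications}\label{s:app}

\subsection{Hypergeometric functions}

\paragraph{Basic definitions}
Let $\alpha$ and $\beta$ be disjoint multisets of $n$ rational numbers in $(0,1]$, with common denominator $N$, and let
\[ f(x)=\sum_{i\geq0}\frac{(\alpha_1)_i\cdots(\alpha_n)_i}{(\beta_1)_i\cdots(\beta_n)_i}\,x^i. \]
For $a\in(\Z/N)^\times$, we write $a\alpha$ and $a\beta$ for the multisets of representatives in $(0,1]$. We identify two units that give the same pair of multisets. For $0\leq\xi<1$ put
\[ Z_a(\xi)=\#\{\gamma\in a\alpha\mid\gamma\leq\xi\}-\#\{\gamma\in a\beta\mid\gamma\leq\xi\}. \]
We assume that $f$ is globally bounded. By Christol's criterion \cite{Chr}, this means that $Z_a\geq0$ for all $a$. We also assume that at least two of the $\beta_j$ equal $1$, since $f$ is algebraic when exactly one does \cite{BH}. Christol's conjecture predicts that $f$ is a diagonal. We do not need this.

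The zero set of $Z_a$ is a union of half-open intervals. Let $\Xi_a$ be the set of their left endpoints, and let $h(a)=\#\Xi_a$. For $p\nmid N$, let $\ell(p)$ be the number of distinct pairs $(p^i\alpha,p^i\beta)$, and put
\[ r(p)=\ell(p)\cdot\min_i h(p^i). \]
Recall that $f$ is \emph{Kummer induced} if $\alpha$ and $\beta$ are both invariant modulo $\Z$ under translation by $1/e$, for some $e\geq2$. If it is not, its differential Galois group contains a classical group. This follows from \cite[Theorem 3.5.8]{Kat90} (see also \cite{BH}), because the monodromy at $0$ is not semisimple. The monodromy at $1$ is a pseudo-reflection.

\begin{theorem}\label{t:hyp}
Theorems \ref{t:image} and \ref{t:degree} apply to $f$ for all large $p$. If $f$ is not Kummer induced, then the following hold for large $p$.
\begin{enumerate}[label=(\Roman*)]
\item If $\ell(p)=1$, then $\Gal_p(f)$ has bounded index in $\GL_{h(1)}(\F_p)$. If also $h(1)\geq2$, then $\deg_p(f)=p^{h(1)}-1$.
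\item Suppose that $n\geq3$, that the differential Galois group contains $\SL_n$, and that $1$ occurs in $\beta$ more often than any other value. Then $\deg_p(f)\asymp p^{r(p)}$.
\end{enumerate}
\end{theorem}

Case (I) includes all large $p\equiv1\bmod N$. For ratios of factorials it includes all large $p$.

\paragraph{The sections}
The following computation is in the tradition of Dwork and Christol (cf.\ \cite{VM,CF}). For $y\geq0$ let $\Pi(\gamma,y)$ be the product of all $c\in\gamma+\Z$ with $0<c\leq y$. Define
\[ Q_a(y)=\frac{\prod_{\gamma\in a\alpha}\Pi(\gamma,y)}{\prod_{\gamma\in a\beta}\Pi(\gamma,y)},\qquad f_{a,\xi}=\sum_{i\geq0}Q_a(i+\xi)x^i. \]
Let $F_a$ be the column of the series $f_{a,\xi}$ with $\xi\in\Xi_a$. Note that $f=f_{1,0}$.

\begin{lemma}\label{l:hypsec}
The entries of all the $F_a$ are linearly independent over $\Q(x)$ and form a vector of Picard--Fuchs type. For large $p$ they are $p$-integral, and the sections of $f\bmod p$ span the same space as the entries of the $F_{p^i}$.
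\end{lemma}
\begin{proof}
Put $Q_a^*(i)=Q_a(i)/\prod(i+\gamma)$, where $\gamma$ runs over the elements of $a\beta$ other than $1$, and let $f_a^*=\sum Q_a^*(i)x^i$. This series is killed by an irreducible hypergeometric operator $L_a^*$ of order $n$, with parameters $(a\alpha,a\beta)$ modulo $\Z$. With $\theta=x\frac{d}{dx}$, we have
\[ f_{a,\xi}=P_\xi(\theta)f_a^*,\qquad P_\xi(s)=\prod_{\gamma\in a\alpha,\ \gamma\leq\xi}(s+\gamma)\prod_{\gamma\in a\beta,\ \xi<\gamma<1}(s+\gamma). \]
For $\xi\in\Xi_a$ these polynomials have degree at most $n-2$. For nonzero $\eta\in\Xi_a$, the value $P_\xi(-\eta)$ vanishes when $\xi<\eta$ but not when $\xi=\eta$. So the $P_\xi$ are linearly independent, and $h(a)<n$. Distinct $a$ give nonisomorphic modules, which proves linear independence. By Euler's integral each $L_a^*$ is a factor of a Picard--Fuchs operator, so the vector has Picard--Fuchs type as in Lemma \ref{l:diag}.

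Let $a'=a/p$, and extend $Z_{a'}$ periodically. Separating the factors divisible by $p$ gives
\[ Q_a(y)=p^{Z_{a'}(y/p)}\,Q_{a'}(y/p)\,\upsilon(y), \]
where $\upsilon(y)$ is a $p$-adic unit. By Wilson's theorem, $\upsilon(y+p)\equiv\upsilon(y)\bmod p$. It follows by induction that $Q_a(y)$ is $p$-integral. It also follows that the $i$-th $p$-section of $f_{a,\xi}$ is a constant multiple of $f_{a',\eta}$, where $\eta=(i+\xi)/p$, and that the constant is nonzero exactly when $Z_{a'}(\eta)=0$. In that case $f_{a',\eta}$ depends only on the interval of zeros containing $\eta$. For large $p$ every such interval occurs.
\end{proof}

\begin{lemma}\label{l:hyprank}
If $f$ is not Kummer induced and $p$ is large, then $r=r(p)$.
\end{lemma}
\begin{proof}
By Lemma \ref{l:hypsec} we have $F_a=A^{[a]}F_{a'}^{(p)}$, where $a'=a/p$. The columns of $A^{[a]}$ are indexed by the intervals $J$ of zeros of $Z_{a'}$. For $0\leq i<p$, the valuation of $Q_a^*(i)$ is the minimum of $Z_{a'}$ on $[\frac ip,\frac{i+1}p)$. Let $y_J\in\F_p[x]$ be the sum of the terms $Q_a^*(i)x^i$ for which this interval meets $J$. The column indexed by $J$ is then a nonzero constant times $(P_\xi(\theta)y_J)_\xi$.

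The coefficients adjacent to the block $y_J$ vanish modulo $p$, so the two-term recurrence gives $L_a^*y_J=0$. If $J$ begins at $\eta$, then $y_J$ vanishes to order $\lfloor p\eta\rfloor$ at $0$. These orders are distinct modulo $p$, so the $y_J$ are independent over $k(x^p)$.

We claim that if $y_1,\dots,y_s\in k(x)$ solve $L_a^*$ and are independent over $k(x^p)$, with $s\leq h(a)$, then the matrix $(P_\xi(\theta)y_l)$ has rank $s$. Otherwise an ultraproduct gives a counterexample in a Picard--Vessiot field $\Omega$ over $\bC(x)$. Extend the scalars of the solution space to $\Omega$. Let $N_1$ be the span of the $y_l$, and let $N_2$ be the kernel of the $\Omega$-linear extension of $y\mapsto(P_\xi(\theta)y)_\xi$, which has codimension $h(a)$. Then $N_1\cap N_2\neq0$, so $N_1+N_2$ is a proper subspace. Field automorphisms preserve rank, so $\dim(gN_1\cap N_2)$ is the same for all $g$ in the differential Galois group. Its identity component acts irreducibly. We may therefore conjugate the pseudo-reflection to an element $g=1+v\otimes\lambda$ with $v\notin N_1+N_2$ and with $\lambda$ nonzero on $N_1\cap N_2$. Then $gN_1\cap N_2=N_1\cap N_2\cap\ker\lambda$ is smaller. This contradiction proves the claim.

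Hence $A^{[a]}M^{(p)}$ has rank $\min(h(a),\operatorname{rank}M)$ for every matrix $M$ over $k(x)$ with $h(a')$ rows. It follows that $A_j$ has rank $r(p)$ for all large $j$. Since $u=A_ju^{(p^j)}$, we get $r\leq r(p)$. Conversely, apply Lemma \ref{l:rel} to a linear relation $R$ between the $u_i$. The resulting $R_i$ are linear relations of bounded degree in $x$, so they are zero by Lemma \ref{l:hypsec}. Thus $RA_j=0$ for large $j$, and $r\geq r(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyp}]
The first sentence is Lemma \ref{l:hypsec}. Part (I) follows from Lemma \ref{l:hyprank} and from Theorem \ref{t:classical} applied to $F_1$.

For (II), we show that the entries of all the $F_a$ are algebraically independent. Then $X$ is an affine space, so $d=\operatorname{rank}A_m=r(p)$ in Theorem \ref{t:degree}.

The monodromy representations $\rho_a$ are Galois conjugate, so the closure of each image contains $\SL_n$. The dual of $\rho_a$ is $\rho_{-a}$. Suppose $\rho_a\cong\chi\otimes\rho_c$ for a character $\chi$. Then $\chi$ is trivial at $1$ because $n\geq3$, and it is trivial at $0$ by the hypothesis on $\beta$. So $\chi$ is trivial and $a=c$. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Kat90}, the Galois group of $\bigoplus\rho_a$ contains a product of copies of $\SL_n$, one for each pair $\{a,-a\}$.

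By the torsor theorem, the Zariski closure of the derivatives of order less than $n$ of all the $f_a^*$ is, in suitable linear coordinates, the closure of the orbit of the solution $(f_a^*)_a$. Under $\SL_n$, a nonzero vector and a nonzero covector have an orbit that is dense in a quadric $\langle v,v^*\rangle=c$. This quadric is not a cylinder, so it dominates every proper linear quotient of the $2n$-dimensional space. The entries of $F_a$ and $F_{-a}$ are $h(a)+h(-a)<2n$ independent linear forms on that space. This gives the required independence.
\end{proof}

\subsection{Examples}

\begin{example}
Christol's test case for his conjecture is $f={}_3F_2(\frac19,\frac49,\frac59;\frac13,1\mid x)$. Here $Z_1$ vanishes on $[0,\frac19)\cup[\frac13,\frac49)$. We find $h(a)=2$ for $a=1,4,7$, and $h(a)=1$ for $a=2,5,8$. The cube of the monodromy at $0$ is unipotent with blocks of sizes $2$ and $1$. There is no such element in $\SO_3$, so the classical group is $\SL_3$. For large $p$, Theorem \ref{t:hyp} gives
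\[ \deg_p(f)=p^2-1\ \text{ if }p\equiv1,\qquad \deg_p(f)\asymp p^2\ \text{ if }p\equiv8,\qquad \deg_p(f)\asymp p^6\ \text{ otherwise}, \]
where the congruences are modulo $9$.
\end{example}

\begin{example}
For $n\geq2$, the series ${}_nF_{n-1}(\frac12,\dots,\frac12;1,\dots,1\mid x)$ has diagonal grade $n$ by \cite{HKM}. It has $h(1)=1$, so its degree is $\asymp p$. In the other direction, fix $e\geq3$ and let
\[ f=\sum_{i\geq0}\binom{ei}{i}^2x^i. \]
This is the Hadamard square of an algebraic series, so its diagonal grade is at most $2$ by \cite{HKM}. After rescaling $x$ it is hypergeometric and not Kummer induced, with $Z_a(\xi)=2\lfloor e\xi\rfloor-2\lfloor(e-1)\xi\rfloor$ for all $a$. This vanishes on the $e-1$ intervals $[\frac j{e-1},\frac{j+1}e)$. For all large $p$ we conclude that
\[ \SL_{e-1}(\F_p)\subset\Gal_p(f)\subset\GL_{e-1}(\F_p),\qquad \deg_p(f)=p^{e-1}-1. \]
Thus neither of the two measures of transcendence bounds the other.
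\end{example}

\section{The dependence on $p$}\label{s:dep}
In \S\ref{s:app} the exponent $d$ depends only on a congruence class of $p$. In general it is not even determined by the Frobenius class of $p$ in a number field.

Let $c_i$ be the constant term of $(1+y+y^{-1}+z+z^{-1})^i$. The equation $1+y+y^{-1}+z+z^{-1}=0$ defines an elliptic curve $E$ of conductor $15$, which has no complex multiplication. Its Hasse invariant modulo $p$ is $c_{p-1}$. The supersingular primes of $E$ form an infinite set \cite{Elk} of density zero \cite{Ser81}, so they are not described by Frobenius classes.

\begin{theorem}
The series $f=\sum_{i\geq0}\binom{2i+1}{i}c_ix^{i+1}$ is a diagonal. For large $p$ we have $\deg_p(f)\asymp p$ if $E$ is supersingular at $p$, and $\deg_p(f)\asymp p^2$ otherwise.
\end{theorem}
\begin{proof}
Let $g=\sum\binom{2i}{i}c_ix^i$. Both $f/x$ and $g$ are Hadamard products of diagonals, and hence are diagonals. We have $c_{i+pj}\equiv c_ic_j\bmod p$ for $0\leq i<p$. Combining this with Lucas's theorem gives
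\begin{equation}\label{e:ex}
g\equiv Pg^p,\qquad f\equiv Qg^p+c_{p-1}f^p\pmod p,
\end{equation}
where $P=1+2x+30x^2+\cdots$ and $Q=x+3x^2+\cdots$ are polynomials of degrees at most $\frac{p-1}2$ and $\frac{p+1}2$. In particular, $g$ is a section of $f$.

The local limit theorem gives $c_i\sim5^{i+1}/(4\pi i)$, so the coefficients of $g$ are asymptotic to $\frac54\,20^i(\pi i)^{-3/2}$. For an algebraic series with this growth, the constant would be an algebraic multiple of $\pi^{-1/2}$ \cite{Fla}. So $g$ is transcendental, and $\deg_p(g)\asymp p$ by Corollary \ref{c:ordinary}. If $c_{p-1}\equiv0$, then $k(x)(f)=k(x)(g)$ and we are done.

Otherwise \eqref{e:ex} is, after scaling $f$ by a constant, an Artin--Schreier equation over $k(x)(g)$. It suffices to show that it has no root in that field, which is a Kummer extension of $k(x)$. A root would have a component $Rg$ in the eigenspace of $g$, with $R\in k(x)$ and
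\[ PR=Q+c_{p-1}R^p. \]
Comparing poles, including those at $\infty$, shows that $R$ is constant. The coefficients of $x$ and $x^2$ then give $2R=1$ and $30R=3$, which is impossible for $p\geq5$. Hence $\deg_p(f)=p\deg_p(g)$.
\end{proof}

In this example $f$ is obtained from $g$ by an integration, and its differential equation is reducible. It is natural to ask if this is the only source of irregularity.

\begin{question}
Let $f\in\Q[[x]]$ be a diagonal whose minimal differential operator is irreducible. Is there a number field such that, for large $p$, the exponent $d$ depends only on the Frobenius class of $p$ in that field?
\end{question}

\begin{thebibliography}{Kat90}
\bibitem[AB]{AB} B. Adamczewski and J. P. Bell, Diagonalization and rationalization of algebraic Laurent series, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
\bibitem[ABC]{ABC} B. Adamczewski, A. Bostan and X. Caruso, Diagonals and algebraicity modulo $p$: a sharper degree bound, arXiv:2601.14920.
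\bibitem[And]{And} Y. Andr\'e, \emph{G-functions and geometry}, Vieweg, 1989.
\bibitem[BH]{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).
\bibitem[CF]{CF} X. Caruso and F. F\"urnsinn, Algorithms for algebraic and arithmetic attributes of hypergeometric functions, arXiv:2601.16105.
\bibitem[CFV]{CFV} X. Caruso, F. F\"urnsinn and D. Vargas-Montoya, Galois groups of reductions modulo $p$ of D-finite series, preprint, 2025.
\bibitem[Chr]{Chr} G. Christol, Fonctions hyperg\'eom\'etriques born\'ees, \emph{Groupe d'\'etude d'analyse ultram\'etrique} 14 (1986--87).
\bibitem[DA]{DA} M. D'Addezio, Parabolicity conjecture of $F$-isocrystals, \emph{Ann. of Math.} 198 (2023).
\bibitem[Del71]{Del71} P. Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).
\bibitem[Del84]{Del84} P. Deligne, Int\'egration sur un cycle \'evanescent, \emph{Invent. Math.} 76 (1984).
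\bibitem[DL]{DL} J. Denef and L. Lipshitz, Algebraic power series and diagonals, \emph{J. Number Theory} 26 (1987).
\bibitem[Elk]{Elk} N. Elkies, The existence of infinitely many supersingular primes for every elliptic curve over $\Q$, \emph{Invent. Math.} 89 (1987).
\bibitem[Fla]{Fla} P. Flajolet, Analytic models and ambiguity of context-free languages, \emph{Theoret. Comput. Sci.} 49 (1987).
\bibitem[Fur]{Fur} H. Furstenberg, Algebraic functions over finite fields, \emph{J. Algebra} 7 (1967).
\bibitem[HKM]{HKM} A. Harder and J. Kramer-Miller, The diagonal and Hadamard grade of hypergeometric functions, arXiv:2504.10354.
\bibitem[Igu]{Igu} J. Igusa, On the algebraic theory of elliptic modular functions, \emph{J. Math. Soc. Japan} 20 (1968).
\bibitem[Kat70]{Kat70} N. Katz, Nilpotent connections and the monodromy theorem, \emph{Publ. Math. IH\'ES} 39 (1970).
\bibitem[Kat90]{Kat90} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.
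\bibitem[Nor]{Nor} M. Nori, On subgroups of $\GL_n(\F_p)$, \emph{Invent. Math.} 88 (1987).
\bibitem[Ser81]{Ser81} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981).
\bibitem[Ser86]{Ser86} J.-P. Serre, Lettre \`a Marie-France Vign\'eras du 10/2/1986, in \emph{\OE uvres} IV, Springer, 2000.
\bibitem[vdPS]{vdPS} M. van der Put and M. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.
\bibitem[VM]{VM} D. Vargas-Montoya, Algebraicity modulo $p$ of generalized hypergeometric series ${}_nF_{n-1}$, \emph{J. Number Theory} (2024).
\end{thebibliography}

\end{document}
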